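\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assertion}{Assertion}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Local classification of Poisson pencils at singular points \\ via transverse structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
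We classify germs of complex or real analytic Poisson pencils $\cP=\{\A+\lambda\B\}$ at arbitrary points. A germ is determined by the transverse Poisson structures of its brackets, regarded as a family over the projective line. Such a family comes from a pencil if and only if an associated vector bundle has no negative summands. In particular, germs of pencils that contain a symplectic structure correspond bijectively to finite collections of one-parameter symplectic deformations of Poisson singularities. We also prove a product theorem valid at singular points, classify singular points with reductive isotropy algebras by their Casimir functions, and determine when Conn's linearization theorem extends to a pencil.
\end{abstract}

\tableofcontents

\section{Introduction}

By a \textbf{Poisson pencil} we mean a family of analytic Poisson brackets
\[ \cP=\{\A_\lambda=\A+\lambda\B\}_{\lambda\in\PP},\qquad \A_\infty=\B, \]
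on a complex or real manifold $M$. We study germs of pencils at a point $x_0\in M$. Two germs are \textbf{isomorphic} if a change of coordinates takes $\A$ to $\A'$ and $\B$ to $\B'$. A value $\lambda$ is \textbf{singular} if $\operatorname{rk}\A_\lambda(x_0)<\max_\mu\operatorname{rk}\A_\mu(x_0)$. A germ has finitely many singular values.

Pencils have been a main source of integrable systems since the work of F.~Magri \cite{Magri}. Near a \textit{generic} point their structure is governed by the Jordan--Kronecker decomposition of the pair $\A(x),\B(x)$, and the following is known.
\begin{enumerate}
\item Pencils with only \textit{Jordan blocks} were classified by F.-J.~Turiel \cite{Turiel94}.
\item An analytic pencil with only \textit{Kronecker blocks} is determined by the web of its symplectic foliations. This is due to I.\,M.~Gelfand and I.~Zakharevich \cite{GZ91,GZ93} in corank one and to Turiel \cite{TurielWebs} in general; see also \cite{Zakh}.
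\item In the \textit{mixed case} Turiel \cite{TurielProduct} proved a product theorem under a necessary condition on the eigenvalues, and I.\,K.~Kozlov \cite{Kozlov1,Kozlov2} proved that all systems which are Hamiltonian w.r.t. the whole pencil are locally bi-integrable.
\end{enumerate}

These results do not cover the points where eigenvalues collide, Jordan blocks appear, or the rank of the pencil drops. Such points matter for dynamics, because the singularities of a bi-Hamiltonian system are tied to them \cite{BI}. As far as we know, only special classes have been described. Some collisions of eigenvalues are modelled on Hilbert schemes of surfaces in \cite{GZ93}. A normal form for nondegenerate pencils whose characteristic polynomial has independent coefficients is given in \cite{BKM}. A.\,V.~Bolsinov and A.\,M.~Izosimov \cite{BI} studied the linear approximation of a pencil at a singular point. Related open questions are collected in \cite{BMMT}.

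For one bracket, the Darboux--Weinstein theorem \cite{Weinstein} says that a germ is determined by its rank and its transverse structure, and that the transverse structure is arbitrary. We prove the analogous statement for pencils.

Let $\Sigma=\{\lambda_1,\dots,\lambda_s\}\subset\PP$ be a nonempty set containing the singular values. The transverse structures of the brackets $\A_\lambda$ at $x_0$ form a family $T_0$ over $\PP\setminus\Sigma$. Near $\lambda_j$ we get a one-parameter deformation $T_j$ of the transverse structure of $\A_{\lambda_j}$. These families, together with their identifications modulo inner automorphisms, form the \textbf{transverse datum} of the germ (Definition~\ref{D:Datum}). Each datum defines a vector bundle
\[ N=\cO(k_1)\oplus\dots\oplus\cO(k_r) \]
on $\PP$, whose generic fibre is the transverse tangent space. Our main theorem has no assumptions on the point $x_0$.

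\begin{theorem}\label{T:Main}
Consider germs of complex or real analytic Poisson pencils whose singular values belong to $\Sigma$.
\begin{enumerate}
\item Two germs are isomorphic if and only if their transverse data are equivalent.
\item A transverse datum comes from a germ if and only if all $k_i\ge0$.
\end{enumerate}
\end{theorem}

A datum may depend on $\lambda$ in an arbitrary holomorphic way. Linearity in $\lambda$, which is the compatibility of $\A$ and $\B$, is replaced by the inequalities $k_i\geq 0$.

The answer is simplest for \textbf{nondegenerate} germs, for which some $\A_\lambda(x_0)$ is invertible. Call a germ at $(x,t)=(0,0)$ of a family of Poisson structures $\pi_t$ on $\C^{2m}$, $m\geq1$, a \textbf{smoothing} if $\pi_0(0)=0$ and $\pi_t(0)$ is invertible for $t\ne0$. Smoothings are isomorphic if they differ by a change of coordinates $x\mapsto\phi_t(x)$ with $\phi_t(0)=0$.

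\begin{theorem}\label{T:Nondeg}
Isomorphism classes of nondegenerate complex germs with singular values $\lambda_1,\dots,\lambda_s$ are in bijection with $s$-tuples of isomorphism classes of smoothings $\pi^{1}_t,\dots,\pi^{s}_t$. Under this bijection
\[ \dim M=2\sum_j\operatorname{ord}_{t=0}\operatorname{Pf}\pi^{j}_t(0). \]
\end{theorem}

\begin{example}
Let $\pi$ be a generically nondegenerate Poisson structure with $\pi(0)=0$. Let $a(t)$ be an arc with $a(0)=0$ that is not contained in the degeneracy locus. Then $\pi(x+a(t))$ is a smoothing. So every such singularity $\pi$ occurs in a nondegenerate pencil, and no classification of pencils can avoid the singularities of single brackets.
\end{example}

Other consequences are a product theorem (Theorem~\ref{T:Product}) and a classification of the singular points with reductive isotropy algebras (Theorem~\ref{T:Reductive}). The latter shows when J.~Conn's theorem \cite{Conn} extends to pencils. Recall that the \textbf{argument shift pencil} \cite{MF} on $\g^*$ consists of the brackets $\{f,g\}_\lambda(x)=\langle x+\lambda a,[df,dg]\rangle$.

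\begin{theorem}\label{T:Conn}
Let $\cP$ be a complex germ such that $\A(x_0)=0$, the linear part of $\A$ is a semisimple Lie algebra $\g$ of rank $r$, and $\B(x_0)$ has corank $r$. Choose local Poisson isomorphisms $\mu_\lambda:(M,\A_\lambda)\to\g^*$ holomorphic in $\lambda$ near $0$ (they always exist). The following are equivalent.
\begin{enumerate}
\item $\cP$ is isomorphic to the germ at the origin of an argument shift pencil on $\g^*$.
\item For each homogeneous invariant $I$ of $\g$, the function $I(\mu_\lambda(x))$ is a polynomial in $\lambda$ of degree at most $\deg I$, and its coefficient of $\lambda^{\deg I}$ does not depend on $x$.
\end{enumerate}
For every $\g$ there are germs that violate these conditions, and they have functional moduli.
\end{theorem}

\begin{remark}
The idea of the proof is to turn an equivalence of data into a dual pair over $\PP$. Its sections turn out to sweep out a Lagrangian submanifold, which is the graph of the required isomorphism. Dual pairs go back to A.~Weinstein \cite{Weinstein} and M.\,V.~Karasev \cite{Karasev}. Recovering a structure from a space of rational curves is the twistor method \cite{HKLR}, applied to pencils in \cite{GZ93}. Lagrangian submanifolds of holomorphic dual pairs are used for generalized K\"ahler metrics in \cite{BGZ}.

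We make no claims in the $C^\infty$ category, where the product theorem of \cite{TurielProduct} is already false.
\end{remark}

\subsection{Conventions}

All objects are holomorphic; the real case is treated in Section~\ref{SubS:Real}. We put $U=\PP\setminus\Sigma$. The discs $\Delta_j$ around $\lambda_j$ are disjoint and are shrunk when needed, and $\Delta_j^*=\Delta_j\setminus\{\lambda_j\}$. The local coordinate $t$ on $\Delta_j$ is $\lambda-\lambda_j$, or $1/\lambda$ if $\lambda_j=\infty$. A bivector is viewed as a map by the rule $\pi\,df=\{f,\cdot\}$. For a symplectic form we put $\iota_{X_F}\Omega=dF$ and $\{F,G\}=X_F(G)$. The letter $J$ denotes a direct sum of blocks $J_2=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\section{Linear algebra}

\begin{assertion}\label{A:Skew}
\begin{enumerate}
\item A holomorphic skew-symmetric matrix of constant rank on a domain $V\ne\PP$ is holomorphically congruent to $J\oplus0$.
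\item A skew-symmetric matrix over $\C\{t\}$ is congruent to $t^{e_1}J_2\oplus\dots\oplus t^{e_k}J_2\oplus0_r$. Its cokernel is $\cO^r\oplus\bigoplus_i(\cO/t^{e_i})^2$.
\end{enumerate}
\end{assertion}

\begin{proof}[Proof of Assertion~\ref{A:Skew}]
By the theorems of Weierstrass and Mittag-Leffler, $\cO(V)$ is a B\'ezout domain. So its finitely generated torsion-free modules are free. Hence the image of the matrix is free and its kernel is a direct summand. On a complement the form is unimodular, and we split off blocks $J_2$ one at a time. For the second part, take an entry of least order, clear its two rows and columns, and use induction.
\end{proof}

A pair of constant bivectors $A,B$ on a vector space $E$ defines a sheaf on $\PP$:
\[ Q_E=\operatorname{Coker}\bigl(A+\lambda B:\ E^*\otimes\cO(-1)\to E\otimes\cO\bigr). \]
The Jordan--Kronecker theorem \cite{Thompson} decomposes the pair into Kronecker and Jordan blocks. Reading off the cokernel of each block gives the following.

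\begin{assertion}\label{A:JK}
A Kronecker block of size $2k+1$, $k\geq 0$, contributes the summand $\cO(k)$ to $Q_E$. A Jordan block of size $2e$ with singular value $\lambda_j$ contributes the summand $(\cO/t^e)^2$ supported at $\lambda_j$.
\end{assertion}

\section{Poisson families}

\subsection{Inner automorphisms and transverse isomorphisms}

\begin{definition}
A \textbf{Poisson family} over a domain $V\subset\PP$ is a germ of a submersion $Y\to V$ along a section $\sigma$, with a Poisson bivector $\pi$ on the fibres that takes values in $\cO(1)$. Isomorphisms must preserve the projection, $\sigma$ and $\pi$.
\end{definition}

Products, dimensions and differentials are always taken fibrewise. If $V\neq\PP$, we trivialize $\cO(1)$ and consider only families $Y=(\C^n,0)\times V$ with $\sigma=\{0\}\times V$. Such a family is just a Poisson structure near $0\in\C^n$ that depends on $\lambda$. We use two kinds of families over $\PP$.
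\begin{itemize}
\item A germ of a pencil gives the family $Y_\cP=(M,x_0)\times\PP$. Conversely, any Poisson family on $(M,x_0)\times\PP$ is a pencil, since sections of $\cO(1)$ are linear in $\lambda$.
\item The total space $W$ of $\cO\oplus\cO(-1)$ carries a nondegenerate fibrewise constant bivector with values in $\cO(1)$. Over $V\ne\PP$ it is $\C^2$ with the standard bracket.
\end{itemize}

Let $\nu(Y)$ be the normal bundle of $\sigma$, and put
\[ Q(Y)=\operatorname{Coker}\bigl(\pi:\nu(Y)^*\otimes\cO(-1)\to\nu(Y)\bigr). \]

\begin{definition}
Let $V\ne\PP$. The group of \textbf{inner automorphisms} of $Y$ is generated by:
\begin{enumerate}
\item time-one maps of Hamiltonian flows whose Hamiltonians $h_u$, $u\in[0,1]$, satisfy $dh_u=0$ along $\sigma$;
\item \textbf{rotations}, that is, maps $\id\times g(\lambda)$ with $g:V\to\mathrm{Sp}(2a)$, taken w.r.t. any decomposition $Y\cong T\times W^a$.
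\end{enumerate}
\end{definition}

Inner automorphisms fix all Casimir functions. They act trivially on $Q(Y)$, because the linearization of $\pi\,dh_u$ along $\sigma$ takes values in the image of $\pi$. A conjugate of an inner automorphism is inner, and so is its product with an identity map.

\begin{definition}
A \textbf{transverse isomorphism} $Y\dashrightarrow Y'$ is a class of isomorphisms $f:Y\times W^a\to Y'\times W^b$. Here $f$ is identified with $f\times\id_W$, and with $f\circ\chi$ for all inner $\chi$.
\end{definition}

Transverse isomorphisms can be composed, inverted, multiplied and restricted to smaller domains. They induce isomorphisms of the sheaves $Q$ and of the algebras of Casimir functions.

\subsection{Darboux--Weinstein theorem with a parameter}

In this subsection $V\ne\PP$. A \textbf{Darboux system} on $Y$ is a tuple of functions $w=(w_1,\dots,w_{2a})$ that vanish on $\sigma$ and satisfy $\{w_i,w_j\}=J_{ij}$. The Hamiltonian flows of the $w_i$ commute. They give an isomorphism $Y\cong T\times W^a$, where $T=\{w=0\}$ and $w$ are the coordinates on $W^a$. The next two lemmas follow the arguments of \cite{Weinstein}.

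\begin{lemma}\label{L:Split}
Let $f_1,\dots,f_{2a}$ vanish on $\sigma$ and satisfy $\{f_i,f_j\}=J_{ij}$ along $\sigma$. Then there is a Darboux system $w$ with $dw=df$ along $\sigma$.

The construction depends analytically on parameters and gives $w=f$ if $f$ is a Darboux system. It still gives a Darboux system if the matrix $\{f_i,f_j\}|_\sigma$ is only close to $J$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Split}]
Put $w_1=f_1$. Its Hamiltonian field is transversal to $\{f_2=0\}$, so there is a unique $w_2$ that vanishes on this hypersurface and satisfies $\{w_1,w_2\}=1$. Then $Y\cong Y_1\times W$ with $Y_1=\{w_1=w_2=0\}$. Restrict the remaining $f_i$ to $Y_1$ and repeat. No choices are made, so the result is defined along the whole section. If $\{f_i,f_j\}|_\sigma=J_{ij}$, no step changes the differentials along $\sigma$.
\end{proof}

\begin{lemma}\label{L:Unique}
Let $w,w'$ be Darboux systems of the same length. If $\pi$ has constant rank along $\sigma$, then $w'\circ\chi=w$ for an inner automorphism $\chi$. Without the rank condition, this holds over a small disc around any point $\lambda_0\in V$.
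\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Unique}]
We treat both cases together. In the second case the linear algebra is done at the point $\sigma(\lambda_0)$ rather than along $\sigma$.
\begin{enumerate}
\item Apply Assertion~\ref{A:Skew} and Lemma~\ref{L:Split} to the factors $\{w=0\}$ and $\{w'=0\}$. This extends both systems to length $\operatorname{rk}\pi$. Now $dw$ and $dw'$ are symplectic bases of $\nu(Y)^*/\Ker\pi$. After a rotation they agree modulo $\Ker\pi$.

\item Consequently, Lemma~\ref{L:Split} applies to $(1-u)w+uw'$ for all $u\in[0,1]$. We obtain a path of Darboux systems $w^u$ from $w$ to $w'$.

\item Consider the equations $\dot w^u_i+\{h_u,w_i^u\}=0$. In the decomposition given by $w^u$, they prescribe the derivatives of $h_u$ along the symplectic factor. Their compatibility condition is the $u$-derivative of the identity $\{w_i^u,w_j^u\}=J_{ij}$. So they have a unique solution that vanishes on $\{w^u=0\}$.
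\end{enumerate}
Since $\dot w^u=0$ on $\sigma$, we have $dh_u=0$ on $\sigma$. The flow $\chi_u$ of $h_u$ satisfies $w^u\circ\chi_u=w$. This proves Lemma~\ref{L:Unique}.
\end{proof}

\begin{corollary}\label{C:Rep}
\begin{enumerate}
\item Let $\dim Y=\dim Y'$. If $\pi$ has constant rank along $\sigma$, then every transverse isomorphism $Y\dashrightarrow Y'$ is represented by an isomorphism $Y\to Y'$. Without the rank condition, this holds over a small disc around any point.
\item Let $Y=T\times W^k$, where the bivector of $T$ vanishes along $\sigma$. Let $L$ be an automorphism of $\nu(Y)$ that preserves $\pi$ and acts trivially on $Q(Y)$. Then $L$ is the differential of an inner automorphism.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{C:Rep}]
\begin{enumerate}
\item Take a representative $f:Y\times W^a\to Y'\times W^a$. By Lemma~\ref{L:Unique} we may assume that $f$ preserves the coordinates on $W^a$. Then it commutes with their flows, so $f=\bar f\times\id$.
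\item Let $w$ be the coordinates on $W^k$. Lemma~\ref{L:Split} gives a Darboux system $w'$ with $dw'=L^*dw$. Lemma~\ref{L:Unique} gives an inner $\chi$ with $w\circ\chi=w'$. The maps $L^*$ and $(d\chi)^*$ agree on the covectors $dw_i$, and both are the identity on $\Ker\pi=Q(Y)^*$. Hence they coincide. \qedhere
\end{enumerate}
\end{proof}

\subsection{Transverse data}

\begin{definition}\label{D:Datum}
A \textbf{transverse datum} over $\Sigma$ consists of:
\begin{enumerate}
\item a family $T_0$ over $U$ whose bivector vanishes along $\sigma$;
\item families $T_j$ over $\Delta_j$, $j=1,\dots,s$, whose bivectors vanish at $\sigma(\lambda_j)$;
\item transverse isomorphisms $g_j:T_0\dashrightarrow T_j$ over $\Delta_j^*$.
\end{enumerate}
Two data are \textbf{equivalent} if there are transverse isomorphisms $\phi_0:T_0\dashrightarrow T_0'$ over $U$ and $\phi_j:T_j\dashrightarrow T_j'$ over small discs such that $\phi_jg_j=g_j'\phi_0$.
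\end{definition}

The maps $g_j$ glue the sheaves $Q(T_0)$ and $Q(T_j)$ into a coherent sheaf $Q$ on $\PP$. We define
\[ N=Q/\mathrm{torsion}\cong\cO(k_1)\oplus\dots\oplus\cO(k_r). \]
Here $r=\dim T_0$, and $\dim T_j$ is the dimension of the fibre of $Q$ at $\lambda_j$. So by Corollary~\ref{C:Rep} the maps $\phi_0,\phi_j$ can always be represented by ordinary isomorphisms.

Now let $\cP$ be a germ whose singular values lie in $\Sigma$. Assertion~\ref{A:Skew} and Lemma~\ref{L:Split} give decompositions
\[ Y_\cP|_U\cong T_0\times W^k,\qquad Y_\cP|_{\Delta_j}\cong T_j\times W^{k-m_j} \]
with $T_0,T_j$ as in Definition~\ref{D:Datum}. Comparing them over $\Delta_j^*$ gives the maps $g_j$. This is the \textbf{transverse datum of $\cP$}. Other decompositions give an equivalent datum, with $\phi_0,\phi_j$ induced by the identity map of $Y_\cP$.

\section{Dual pairs}

\begin{definition}
A \textbf{dual pair} between Poisson families $Y$ and $Y'$ is a Poisson family $S$ of dimension $\dim Y+\dim Y'$, given by an $\cO(-1)$-valued symplectic form $\Omega$. It is equipped with submersions $s:S\to Y$ and $\tau:S\to Y'$ that preserve the projections and the sections and satisfy
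\begin{equation}\label{Eq:Dual}
\{s^*f,s^*g\}=-s^*\{f,g\},\quad \{\tau^*f',\tau^*g'\}=\tau^*\{f',g'\},\quad \{s^*f,\tau^*f'\}=0.
\end{equation}
\end{definition}

\subsection{Three constructions}

The first construction is due to Karasev \cite{Karasev}; see also \cite{FM}. We prove it here because we need it globally over $\PP$.

\begin{lemma}\label{L:Karasev}
Let $Y$ be a Poisson family whose underlying germ is that of a vector bundle $F$ along its zero section. Then there is a dual pair between $Y$ and itself.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Karasev}]
Let $S$ be the germ of $F\oplus(F^*\otimes\cO(-1))$ along the zero section. For $(x,p)\in S$, let $x(u)$ be the solution of $\dot x=\pi(x)p$ with $x(0)=x$. Put
\[ s=x(0),\qquad\tau=x(1),\qquad\bar x=\int_0^1x(u)\,du,\qquad\Omega=\sum_i dp_i\wedge d\bar x^i. \]
At $p=0$ we have $s=\tau=\bar x=x$. So $s,\tau$ are submersions and $\Omega$ is symplectic.

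Fix a point $(x,p)$, and let $D(u)$ be the Jacobian matrix of the field $\pi p$ at $x(u)$. This field is Hamiltonian, so $\dot\pi=D\pi+\pi D^T$ along $x(u)$. A tangent vector $v=(\xi(0),\eta)$ defines a variation $\xi(u)$ of the trajectory, with $\dot\xi=D\xi+\pi\eta$.

Let $\beta(u)$ be a solution of $\dot\beta=-D^T\beta+\eta$. By a suitable choice of $\eta$ we can prescribe both $\beta(0)$ and $\beta(1)$. This is clear for $p=0$, and therefore holds for small $p$. Choose $\xi(0)=\pi\beta(0)$. Then $\xi=\pi\beta$ for all $u$, since both sides solve the same equation. For any other tangent vector $(\xi'(0),\eta')$ we get
\[ \frac{d}{du}\langle\beta,\xi'\rangle=\langle\eta,\xi'\rangle+\langle\beta,\pi\eta'\rangle=\langle\eta,\xi'\rangle-\langle\eta',\xi\rangle. \]
Integrating over $[0,1]$, we find
\[ \iota_v\Omega=\tau^*\beta(1)-s^*\beta(0),\qquad ds(v)=\pi\beta(0),\qquad d\tau(v)=\pi\beta(1). \]
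The cases $\beta(0)=0$ and $\beta(1)=0$ give \eqref{Eq:Dual}. This proves Lemma~\ref{L:Karasev}.
\end{proof}

\begin{lemma}\label{L:Lift}
Let $S$ be a dual pair between $Y$ and $Y'$ over $V\ne\PP$. Every inner automorphism $\chi$ of $Y'$ lifts to an automorphism $\hat\chi$ of $S$ with $s\hat\chi=s$ and $\tau\hat\chi=\chi\tau$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Lift}]
If $\chi$ is the time-one map of $h_u$, take the time-one map of $\tau^*h_u$. It fixes the section because $dh_u=0$ there. It has the required properties by \eqref{Eq:Dual}.

Let $\chi=\id\times g$ be a rotation of $Y'\cong T\times W^a$, and let $w$ be the coordinates on $W^a$. Then $\tau^*w$ is a Darboux system, so $S\cong S_1\times W^a$. Functions pulled back from $Y$ or from $T$ commute with $\tau^*w$, so they are constant along $W^a$. Take $\hat\chi=\id\times g$.
\end{proof}

\begin{lemma}\label{L:Restrict}
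If $S$ is a dual pair between $Y\times W^a$ and $Y'\times W^b$, then $S^\circ=s^{-1}(Y\times0)\cap\tau^{-1}(Y'\times0)$ is a dual pair between $Y$ and $Y'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Restrict}]
The statement is local on the base. Let $w,w'$ be the coordinates on $W^a,W^b$. Up to signs, $(s^*w,\tau^*w')$ is a Darboux system. Hence $S\cong S^\circ\times W^{a+b}$, and $\dim S^\circ=\dim Y+\dim Y'$. Functions pulled back from $Y$ or $Y'$ commute with this system, so they are functions on $S^\circ$. Their brackets and the independence of their differentials are the same on $S^\circ$ as on $S$.
\end{proof}

\subsection{Dual pairs between pencils}

We use the following case of K.~Kodaira's theorem \cite{Kodaira}. Suppose that a section $\sigma$ of a submersion onto $\PP$ has normal bundle $\nu$ with $H^1(\PP,\nu)=0$. Then the sections close to $\sigma$ form a complex manifold whose tangent space at $\sigma$ is $H^0(\PP,\nu)$.

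\begin{theorem}\label{T:Rigid}
If there is a dual pair between $Y_\cP$ and $Y_{\cP'}$ over $\PP$, then the germs $\cP$ and $\cP'$ are isomorphic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:Rigid}]
Let $n=\dim M$ and $n'=\dim M'$. We argue in three steps.
\begin{enumerate}
\item \textit{The normal bundle.} By \eqref{Eq:Dual} and a count of dimensions, $\Omega$ identifies $\Ker ds$ with $\tau^*T^*M'\otimes\cO(-1)$. The same holds with $s$ and $\tau$ exchanged. This gives exact sequences
\[ 0\to\cO(-1)^{n'}\to\nu(S)\xrightarrow{\,ds\,}\cO^n\to0,\qquad 0\to\cO(-1)^{n}\to\nu(S)\xrightarrow{\,d\tau\,}\cO^{n'}\to0. \]
The sheaf $\cO(-1)$ has no cohomology. Hence $H^1(\nu(S))=0$, and $ds$, $d\tau$ map $H^0(\nu(S))$ isomorphically onto $T_{x_0}M$, $T_{x_0'}M'$. In particular, $n=n'$.

\item \textit{The map.} Let $\Lambda$ be Kodaira's manifold of sections of $S$. A section of $M\times\PP$ close to $\{x_0\}\times\PP$ is constant, and likewise for $M'$. So $s$ and $\tau$ define maps $\Lambda\to M$ and $\Lambda\to M'$. By Step~1 they are local biholomorphisms. They give a biholomorphic germ $\Psi:M\to M'$ that does not depend on $\lambda$.

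\item \textit{The map is Poisson.} The evaluation map $\Lambda\times\PP\to S$ is an embedding, since its composition with $s$ is invertible. The pullback of $\Omega$ is a section of $\bigwedge^2T^*\Lambda\otimes\cO(-1)$, so it vanishes. Thus the image is Lagrangian in each fibre. For a function $f$ on $M'$, the function $\tau^*f-s^*\Psi^*f$ vanishes on this Lagrangian submanifold. Therefore the bracket of two such functions vanishes on it too. By \eqref{Eq:Dual} this means that
\[ \Psi^*\{f,g\}'_\lambda=\{\Psi^*f,\Psi^*g\}_\lambda\qquad\text{for all }\lambda. \]
\end{enumerate}
This proves Theorem~\ref{T:Rigid}.
\end{proof}

\section{Main theorem}

We prove Theorem~\ref{T:Main} in the following more detailed form.

\begin{theorem}\label{T:MainGen}
The transverse datum defines a bijection between
\begin{itemize}
\item isomorphism classes of germs of Poisson pencils with singular values in $\Sigma$;
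\item equivalence classes of transverse data over $\Sigma$ with all $k_i\geq0$.
\end{itemize}
The Kronecker blocks of the pencil at $x_0$ have sizes $2k_i+1$. Its Jordan blocks with singular value $\lambda_j$ have sizes $2e$, where the summands $(\cO/t^e)^2$ form the torsion of $Q$ at $\lambda_j$.
\end{theorem}

The sheaf $Q$ of a pencil is the sheaf $Q_E$ of the pair $\A(x_0),\B(x_0)$. So the inequalities $k_i\ge0$ and the description of the blocks follow from Assertion~\ref{A:JK}. Isomorphic germs have equivalent data by construction. It remains to prove injectivity and surjectivity.

In both parts we glue germs over $U$ and over the $\Delta_j$ by isomorphisms over $\Delta_j^*$. There are no triple overlaps. Shrinking the cover slightly and taking thin neighbourhoods of the sections, we obtain an ordinary complex manifold containing a copy of $\PP$.

\subsection{A pencil is determined by its transverse datum}

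Suppose that the data of $\cP$ and $\cP'$ are equivalent. Then there are transverse isomorphisms $Y_\cP\dashrightarrow Y_{\cP'}$ over $U$ and over each $\Delta_j$ that agree over $\Delta_j^*$. Put
\[ \hat Y=Y_\cP\times W^a,\qquad \hat Y'=Y_{\cP'}\times W^b. \]
For suitable large $a,b$ we get isomorphisms $\phi_0:\hat Y\to\hat Y'$ over $U$ and $\phi_j:\hat Y\to\hat Y'$ over $\Delta_j$ such that
\[ \phi_j=\phi_0\circ\chi_j\quad\text{over }\Delta_j^*, \]
where $\chi_j$ is an inner automorphism of $\hat Y$.

A choice of coordinates on $M$ makes $\hat Y$ a germ of a vector bundle. By Lemma~\ref{L:Karasev} there is a dual pair $(G,s,\tau)$ between $\hat Y$ and itself over $\PP$. Let $\hat\chi_j$ be the lifts given by Lemma~\ref{L:Lift}. Glue $G|_{\Delta_j}$ to $G|_U$ by the maps $\hat\chi_j$, and call the result $S$.

The form $\Omega$ and the map $s$ are well defined on $S$. The maps $\phi_0\tau$ and $\phi_j\tau$ also agree, because
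\[ \phi_0\tau\hat\chi_j=\phi_0\chi_j\tau=\phi_j\tau. \]
So $S$ is a dual pair between $\hat Y$ and $\hat Y'$ over $\PP$. Lemma~\ref{L:Restrict} gives a dual pair between $Y_\cP$ and $Y_{\cP'}$. By Theorem~\ref{T:Rigid}, $\cP\cong\cP'$.

\subsection{Realization of transverse data}

Take a datum with all $k_i\ge0$, and write $\dim T_j=r+2m_j$. We shall glue its families so that the section has a trivial normal bundle.

\begin{enumerate}
\item \textit{A constant model.} By Assertion~\ref{A:Skew}, the torsion of $Q$ at $\lambda_j$ is a sum of modules $(\cO/t^e)^2$ with $e>0$. There are exactly $m_j$ of them, since the bivector of $T_j$ vanishes at $\sigma(\lambda_j)$. By Assertion~\ref{A:JK} there is a pair of constant bivectors on a space $E$ such that $Q_E$ has the same torsion and $Q_E/\mathrm{torsion}\cong N$. Fix this isomorphism and write $\dim E=r+2k$. Clearly $k\ge m_j$. Put
\[ Y_0=T_0\times W^k,\qquad Y_j=T_j\times W^{k-m_j}. \]

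\item \textit{Linear identifications.} By Assertion~\ref{A:Skew} there are isomorphisms
\[ L_0:E\otimes\cO\to\nu(Y_0)\ \text{ over }U,\qquad L_j:E\otimes\cO\to\nu(Y_j)\ \text{ over }\Delta_j \]
that preserve the bivectors. In each normal form, the zero block projects isomorphically onto the cokernel modulo torsion. We may change the basis of this block arbitrarily. So we can assume that $L_0$ and all $L_j$ induce the fixed isomorphism $Q_E/\mathrm{torsion}\cong N$.

\item \textit{Gluing maps.} By Corollary~\ref{C:Rep}(1), the class $g_j$ is represented by an isomorphism $\psi_j:Y_0\to Y_j$ over $\Delta_j^*$. Along $\sigma$, the maps $d\psi_j$ and $L_jL_0^{-1}$ both preserve the bivectors, and they induce the same map on $Q$. By Corollary~\ref{C:Rep}(2) we can compose $\psi_j$ with an inner automorphism so that
\begin{equation}\label{Eq:Cocycle} d\psi_j=L_jL_0^{-1}\quad\text{along }\sigma. \end{equation}

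\item \textit{The pencil.} Glue $Y_0$ and the $Y_j$ by the maps $\psi_j$. We obtain a Poisson family $Y$ over $\PP$, and $\nu(Y)\cong E\otimes\cO$ by \eqref{Eq:Cocycle}. Let $M$ be Kodaira's manifold of sections of $Y$. Since $\nu(Y)$ is trivial, the evaluation map $M\times\PP\to Y$ is an isomorphism of germs. Hence $Y=Y_\cP$ for a pencil $\cP$ on $M$. Its transverse datum is the given one.
\end{enumerate}
This proves Theorem~\ref{T:MainGen} in the complex case.

\begin{example}
Let $\pi$ be a nonzero homogeneous quadratic Poisson structure on $\C^r$, and let $k\ge0$. Since $\pi$ is invariant under dilations, it defines a bivector on the fibres of $\cO(k)^r$. Multiplying it by a nonzero section of $\cO(1)$, we get a datum with $N=\cO(k)^r$. So there is a pencil in dimension $r(2k+1)$ in which every bracket but one has transverse structure proportional to $\pi$ at $x_0$. At this point the rank of the whole pencil drops.
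\end{example}

\subsection{Real analytic pencils}\label{SubS:Real}

Replace a real pencil by its complexification. Take $\Sigma$ to be invariant under conjugation and to contain $\infty$. In the definition of a real datum and of an equivalence, we require all families, isomorphisms, Hamiltonians and rotations to be compatible with conjugation.

The proof above then applies, once all choices are made compatibly with conjugation. At a pair of non-real points of $\Sigma$, we make the choices at one point and conjugate them. Over $U$ and at real points, the only choices are linear-algebraic.
\begin{itemize}
\item Assertion~\ref{A:Skew} holds, with the same proof, for functions satisfying $f(\bar\lambda)=\overline{f(\lambda)}$.
\item A real vector bundle on $\PP$ is a sum of bundles $\cO(k_i)$ over $\mathbb{R}$.
\item The pair of bivectors on $E$ can be taken real. A pair of conjugate Jordan blocks is obtained by viewing one complex block as a real one.
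\end{itemize}
All other constructions are canonical. Hence conjugation acts on Kodaira's manifolds of sections and fixes their base points. It follows that the map $\Psi$ and the pencil $\cP$ constructed above are real. This completes the proof of Theorems~\ref{T:MainGen} and~\ref{T:Main}.

\section{Applications}

In this section all germs are complex.

\subsection{Nondegenerate pencils and products}

\begin{proof}[Proof of Theorem~\ref{T:Nondeg}]
Let $\Sigma$ be the set of singular values. A germ is nondegenerate exactly when $r=0$. In this case $T_0$ is a point, $N=0$, and the $T_j$ are smoothings.

By Lemma~\ref{L:Split}, each smoothing is transversely isomorphic to a point over $\Delta_j^*$. By Corollary~\ref{C:Rep}(1) this transverse isomorphism is unique. Hence the maps $g_j$ carry no information. By the same corollary, two smoothings are transversely isomorphic near $\lambda_j$ only if they are isomorphic. Now apply Theorem~\ref{T:MainGen}. The dimension formula holds because the exponents in Assertion~\ref{A:Skew}(2) add up to the order of the Pfaffian.
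\end{proof}

The next statement is a counterpart of Turiel's product theorem \cite{TurielProduct} for arbitrary points.

\begin{theorem}\label{T:Product}
Suppose that one of the families $T_j$ of a germ $\cP$ is a product $T'\times T''$, where $T''$ is a smoothing. Then $\cP\cong\cP'\times\cP''$, where $\cP''$ is the nondegenerate germ with singular value $\lambda_j$ that corresponds to $T''$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:Product}]
Over $\Delta_j^*$ the family $T''$ is transversely isomorphic to a point. So $g_j$ defines a transverse isomorphism $T_0\dashrightarrow T'$. Replacing $T_j$ by $T'$ gives a datum with the same bundle $N$, which comes from a germ $\cP'$. The datum of $\cP'\times\cP''$ is the product of the data of the factors, and so it is equivalent to the datum of $\cP$.
\end{proof}

\subsection{Points of maximal rank}

We say that $x_0$ has \textbf{maximal rank} if the generic rank of the brackets near $x_0$ equals $\max_\lambda\operatorname{rk}\A_\lambda(x_0)$. Equivalently, the bracket of $T_0$ is zero. We then write $Z=T_0$ and call it the \textbf{leaf space}. Functions on $Z$ are the functions $C(x,\lambda)$ that are Casimir functions of $\A_\lambda$ for each $\lambda$. In the same way, $T_j$ has a leaf space over $\Delta_j^*$.

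\begin{theorem}\label{T:MaxRank}
Two germs at points of maximal rank are isomorphic if and only if there is an isomorphism $Z\to Z'$ over $U$ that is induced, near each $\lambda_j$, by an isomorphism $T_j\to T_j'$.

Conversely, take $Z=(\C^r,0)\times U$, families $T_j$ as in Definition~\ref{D:Datum} that have constant corank $r$ over $\Delta_j^*$, and any identifications of their leaf spaces with $Z$. These come from a germ if and only if all $k_i\geq0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:MaxRank}]
A transverse isomorphism between families with zero bracket is represented by an isomorphism, by Corollary~\ref{C:Rep}(1). This representative is unique, since inner automorphisms fix Casimir functions. So the $g_j$ are exactly identifications of leaf spaces, and the theorem is a special case of Theorem~\ref{T:MainGen}.
\end{proof}

If there are no singular values, the brackets of the $T_j$ vanish too, and the leaf space extends over $\PP$. We recover the theorem of Gelfand, Zakharevich and Turiel that a Kronecker pencil is determined by its web.

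\subsection{Reductive singular points}

Let $x_0$ have maximal rank. Assume that $\Sigma$ is the set of singular values and that $\infty\notin\Sigma$. The space $\g_j=\Ker\A_{\lambda_j}(x_0)$ is a Lie algebra, the isotropy algebra of $\A_{\lambda_j}$.

\begin{definition}
The point $x_0$ is \textbf{reductive} if each $\g_j$ is reductive of rank $r$ and all Jordan blocks at $x_0$ are $2\times2$.
\end{definition}

For instance, take an argument shift pencil on a reductive Lie algebra, with $a$ regular. A point $x_0$ is reductive if each singular element of the line $x_0+\lambda a$ is semisimple and $a$ restricts to a regular covector on its centralizer.

We need two known results.
\begin{itemize}
\item \textit{Levi decomposition} (N.\,T.~Zung \cite{Zung}, extending \cite{Conn}). Suppose that an analytic Poisson structure vanishes at a point, and that its linear part has Levi decomposition $\mathfrak{s}\ltimes\mathfrak{r}$. Then there are analytic coordinates $(x,y)$, corresponding to bases of $\mathfrak s$ and $\mathfrak r$, in which all brackets $\{x_i,x_l\}$ and $\{x_i,y_l\}$ are linear.
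\item \textit{Kostant's theorem} \cite{Kostant}. Let $I_1,\dots,I_r$ be basic homogeneous invariants of a reductive Lie algebra $\g$, of degrees $d_1,\dots,d_r$. They define a surjective submersion from the set of regular elements of $\g^*$ onto $\C^r$, and its fibres are coadjoint orbits.
\end{itemize}

\begin{lemma}\label{L:Levi}
At a reductive point, $T_j$ is isomorphic to $\g_j^*\times\Delta_j$ with the Lie--Poisson bracket and a section $t\mapsto t\,b_j(t)$, where $b_j(0)$ is regular.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:Levi}]
View the total space of $T_j$ as a Poisson manifold with Casimir function $t$. Its linear part at $\sigma(\lambda_j)$ is a central extension of $\g_j=\mathfrak s\oplus\mathfrak z$ by $dt$. By complete reducibility, the Levi factor $\mathfrak s$ acts trivially on the radical. So in Levi coordinates $\{x_i,y_l\}=0$.

The rank of the bracket is at most $\dim\g_j-r$. This number is already the generic rank of the Lie--Poisson bracket of $\mathfrak s$. Hence $\{y_i,y_l\}=0$. Since $dt$ lies in the radical, we can replace one of the $y_l$ by $t$. Thus $T_j\cong\g_j^*\times\Delta_j$.

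The section passes through the origin at $t=0$, so it has the form $t\,b_j(t)$. Along the section, the bivector is $t$ times the Lie--Poisson bivector at $b_j(t)$. All Jordan blocks are $2\times2$, so all exponents in Assertion~\ref{A:Skew}(2) equal $1$. This means that $b_j(0)$ is regular.
\end{proof}

Under any isomorphism as in Lemma~\ref{L:Levi}, the basic invariants of $\g_j$ become functions $C^j_1,\dots,C^j_r$ on $Z$ over $\Delta_j^*$. We call them a \textbf{normalized system} of Casimir functions. Their degrees $d_k$ depend on $j$, which we omit from the notation.

\begin{theorem}\label{T:Reductive}
Fix the singular values $\lambda_j$ and non-abelian reductive Lie algebras $\g_j$ of rank $r$.
\begin{enumerate}
\item Two germs at reductive points with these $\lambda_j,\g_j$ are isomorphic if and only if some isomorphism $Z\to Z'$ takes, for each $j$, a normalized system to a normalized system.
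\item Let $C^j_k$ be functions on $Z=(\C^r,0)\times U$ over $\Delta_j^*$. They are normalized systems of such a germ if and only if the following conditions hold:
\begin{enumerate}
\item $dC^j_1,\dots,dC^j_r$ are independent along $\sigma$;
\item the functions $t^{-d_k}C^j_k|_\sigma$ are holomorphic at $t=0$;
\item the extension of $\nu(Z)^*$ to $\PP$ by the frames $t^{1-d_k}dC_k^j$ has no summand of positive degree.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:Reductive}]
\begin{enumerate}
\item An isomorphism of germs clearly preserves the set of normalized systems. Conversely, suppose that the systems correspond. Restricting them to the sections, we get $I_k(b_j(t))=I_k(b_j'(t))$ for all $k$.

Let $G$ be the adjoint group of $\g_j$. By Kostant's theorem, the map $(g,t)\mapsto(\operatorname{Ad}^*_g b_j(t),t)$ is a surjective submersion from $G\times\Delta_j$ onto the manifold of pairs $(y,t)$ with $y$ regular and $I_k(y)=I_k(b_j(t))$ for all $k$. So $b_j'(t)=\operatorname{Ad}^*_{g(t)}b_j(t)$ for a holomorphic $g(t)$. The map $\operatorname{Ad}^*_{g(t)}$ is an isomorphism $T_j\to T_j'$ that preserves all $I_k$. Hence it induces the given map of leaf spaces, and Theorem~\ref{T:MaxRank} applies.

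\item In the model of Lemma~\ref{L:Levi} we have, along $\sigma$,
\[ C_k^j=t^{d_k}I_k(b_j(t)),\qquad dC^j_k=t^{d_k-1}dI_k(b_j(t)). \]
The covectors $dI_k(b_j(t))$ form a frame of $N^*$ near $\lambda_j$. So the bundle in (c) is $N^*$, and the three conditions are necessary.

Conversely, by (b) and Kostant's theorem there are arcs $b_j(t)$ of regular elements with $I_k(b_j(t))=t^{-d_k}C^j_k|_\sigma$. They define families $T_j$. By (a), the equations $I_k=C_k^j$ identify their leaf spaces with $Z$. By (c) and Theorem~\ref{T:MaxRank}, this datum comes from a germ. Its isotropy algebras are the $\g_j$, and its Jordan blocks are $2\times 2$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Theorem~\ref{T:Conn}}

We have $\A_\lambda(x_0)=\lambda\B(x_0)$. So the only singular value is $0$, all Jordan blocks are $2\times2$, and $T_1=M\times\Delta_1$.

\begin{enumerate}
\item \textit{Existence of $\mu_\lambda$.} In the proof of Lemma~\ref{L:Levi} there is now only one coordinate $y$, so no rank assumption is needed to get $T_1\cong\g^*\times\Delta_1$. This gives the maps $\mu_\lambda$. It also shows that the generic corank is $r$. Thus $x_0$ is a reductive point, $\mu_\lambda(x_0)=\lambda b(\lambda)$ with $b(0)$ regular, and $C_k=I_k\circ\mu_\lambda$ is a normalized system.

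\item \textit{Independence of the choice.} Two choices of $\mu_\lambda$ differ by local Poisson automorphisms of $\g^*$. These fix the origin, which is the only zero of the bracket. Their linear parts are automorphisms of $\g$, whose outer class does not depend on $\lambda$.

Consider a Poisson automorphism tangent to the identity. Its lowest nonlinear term is a $1$-cocycle of $\g$ with values in some $S^m\g$. By Whitehead's lemma this term is a Hamiltonian field. Removing such terms one by one, we see that the automorphism preserves the invariants to all orders.

So the functions $I\circ\mu_\lambda$ are well defined up to replacing all $I$ by $I\circ\theta$, for one automorphism $\theta$ of $\g$. In particular, condition~(2) does not depend on $\mu_\lambda$. For an argument shift pencil we can take $\mu_\lambda(x)=x+\lambda a$. Hence (1) implies (2).

\item \textit{Sufficiency.} Assume (2) and put $a=b(0)$. The polynomials $C_k(x_0,\lambda)$ and $dC_k(x_0,\lambda)$ have degrees at most $d_k$ and $d_k-1$, and they vanish to at least these orders at $\lambda=0$. Therefore
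\[ C_k(x_0,\lambda)=\lambda^{d_k}I_k(a),\qquad dC_k(x_0,\lambda)=\lambda^{d_k-1}\,dI_k(a)\circ d\mu_0. \]
It follows that the Casimir functions
\[ c_k=\lambda^{1-d_k}\bigl(C_k-\lambda^{d_k}I_k(a)\bigr) \]
are holomorphic over $\PP\setminus\{0\}$, vanish on $\sigma$ and have independent differentials there. So they are coordinates on $Z$. The same is true for the argument shift pencil defined by $a$. The isomorphism of leaf spaces that matches the $c_k$ also matches the $C_k$. By Theorem~\ref{T:Reductive}(1) the two germs are isomorphic.

\item \textit{Moduli.} Let $c_1,\dots,c_r$ be the coordinates on $Z=(\C^r,0)\times(\PP\setminus\{0\})$. For arbitrary germs $\beta_k\in\C\{\lambda\}$ put
\[ C_k=\lambda^{d_k-1}c_k+\lambda^{d_k}\beta_k(\lambda). \]
The conditions of Theorem~\ref{T:Reductive}(2) hold, with $N=\cO^r$. The resulting pencil has dimension $\dim\g$ and satisfies the hypotheses of Theorem~\ref{T:Conn}. By Step~2, the functions $\beta_k(\lambda)=\lambda^{-d_k}I_k(\mu_\lambda(x_0))$ are invariants of this germ, up to the finite group of outer automorphisms of $\g$. Condition~(2) holds only if they are all constant.
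\end{enumerate}
This proves Theorem~\ref{T:Conn}.

\begin{thebibliography}{99}

\bibitem{BGZ} F.~Bischoff, M.~Gualtieri, M.~Zabzine, ``Morita equivalence and the generalized K\"ahler potential'', {\tt arXiv:1804.05412}

\bibitem{BI} A.\,V.~Bolsinov, A.\,M.~Izosimov, ``Singularities of bi-Hamiltonian systems'', \textit{Comm. Math. Phys.}, \textbf{331} (2014), 507--543

\bibitem{BKM} A.\,V.~Bolsinov, A.\,Yu.~Konyaev, V.\,S.~Matveev, ``Nijenhuis geometry'', \textit{Adv. Math.}, \textbf{394} (2022), 108001

\bibitem{BMMT} A.\,V.~Bolsinov, V.\,S.~Matveev, E.~Miranda, S.~Tabachnikov, ``Open problems, questions, and challenges in finite-dimensional integrable systems'', {\tt arXiv:1804.03737}

\bibitem{Conn} J.\,F.~Conn, ``Normal forms for analytic Poisson structures'', \textit{Ann. of Math.}, \textbf{119} (1984), 577--601

\bibitem{FM} P.~Frejlich, I.~M\u{a}rcu\c{t}, ``On dual pairs in Dirac geometry'', {\tt arXiv:1602.02700}

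\bibitem{GZ91} I.\,M.~Gelfand, I.~Zakharevich, ``Webs, Veronese curves, and bihamiltonian systems'', \textit{J. Funct. Anal.}, \textbf{99} (1991), 150--178

\bibitem{GZ93} I.\,M.~Gelfand, I.~Zakharevich, ``On the local geometry of a bihamiltonian structure'', \textit{The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993, 51--112

\bibitem{HKLR} N.\,J.~Hitchin, A.~Karlhede, U.~Lindstr\"om, M.~Ro\v{c}ek, ``Hyperk\"ahler metrics and supersymmetry'', \textit{Comm. Math. Phys.}, \textbf{108} (1987), 535--589

\bibitem{Karasev} M.\,V.~Karasev, ``Analogues of the objects of Lie group theory for nonlinear Poisson brackets'', \textit{Math. USSR-Izv.}, \textbf{28} (1987), 497--527

\bibitem{Kodaira} K.~Kodaira, ``A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds'', \textit{Ann. of Math.}, \textbf{75} (1962), 146--162

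\bibitem{Kostant} B.~Kostant, ``Lie group representations on polynomial rings'', \textit{Amer. J. Math.}, \textbf{85} (1963), 327--404

\bibitem{Kozlov1} I.\,K.~Kozlov, ``Local bi-integrability of bi-Hamiltonian systems via bi-Poisson reduction'', {\tt arXiv:2410.20574}

\bibitem{Kozlov2} I.\,K.~Kozlov, ``Local bi-integrability of bi-Hamiltonian systems, Part II: Real smooth case'', {\tt arXiv:2410.21642}

\bibitem{Magri} F.~Magri, ``A simple model of the integrable Hamiltonian equation'', \textit{J. Math. Phys.}, \textbf{19} (1978), 1156--1162

\bibitem{MF} A.\,S.~Mishchenko, A.\,T.~Fomenko, ``Euler equations on finite-dimensional Lie groups'', \textit{Math. USSR-Izv.}, \textbf{12} (1978), 371--389

\bibitem{Thompson} R.\,C.~Thompson, ``Pencils of complex and real symmetric and skew matrices'', \textit{Linear Algebra Appl.}, \textbf{147} (1991), 323--371

\bibitem{Turiel94} F.-J.~Turiel, ``Classification locale simultan\'ee de deux formes symplectiques compatibles'', \textit{Manuscripta Math.}, \textbf{82} (1994), 349--362

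\bibitem{TurielWebs} F.-J.~Turiel, ``On the local theory of Veronese webs'', {\tt arXiv:1001.3098}

\bibitem{TurielProduct} F.-J.~Turiel, ``The local product theorem for bihamiltonian structures'', {\tt arXiv:1107.2243}

\bibitem{Weinstein} A.~Weinstein, ``The local structure of Poisson manifolds'', \textit{J. Differential Geom.}, \textbf{18} (1983), 523--557

\bibitem{Zakh} I.~Zakharevich, ``Kronecker webs, bihamiltonian structures, and the method of argument translation'', \textit{Transform. Groups}, \textbf{6} (2001), 267--300

\bibitem{Zung} N.\,T.~Zung, ``Levi decomposition of analytic Poisson structures and Lie algebroids'', \textit{Topology}, \textbf{42} (2003), 1403--1420

\end{thebibliography}
\end{document}
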